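\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremnonumber}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notations}[theorem]{Notations}
\newtheorem{reminders}[theorem]{Reminders}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{openquestion}[theorem]{Open question}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fP}{\mathfrak P}
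\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\kos}{/\!\!/}
\newcommand{\Lotimes}{\otimes^{\mathbb L}}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[A Darboux theorem for dg-categories]{Recovering critical loci from their categories:\\ a Darboux theorem for $2$-periodic dg-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

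\begin{abstract}
Categorical Donaldson--Thomas theory starts from a $(-1)$-shifted symplectic space and forms the categories of matrix factorizations of its Darboux charts. We go in the opposite direction.

Consider a proper $2$-periodic Calabi--Yau category whose Hochschild cohomology is noetherian and local, and whose bimodules are generated by the diagonal. We prove that its Hochschild cochains are the functions on a finite-dimensional formal odd symplectic space, with differential given by a canonical Hamiltonian. The Hamiltonian determines the category up to a Clifford twist. The support of the category may have any dimension, and it is a critical locus up to a finite surjection. In dimension at most one the category is a category of matrix factorizations.

As an application, every sheaf of categories that is locally given by matrix factorizations determines a d-critical structure on the underlying space.
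\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the Darboux theorem of Brav--Bussi--Joyce \cite{BBJ}, a $(-1)$-shifted symplectic scheme is locally the derived critical locus of a function $f$ on a smooth scheme $U$. Invariants of Donaldson--Thomas type are obtained by gluing singularity invariants of such charts: vanishing cycles \cite{BBDJS}, motivic Milnor fibres \cite{BJM} and, as conjectured by Kontsevich--Soibelman and Toda, the $2$-periodic categories $\MF(U,f)$ of matrix factorizations. Hennion--Holstein--Robalo \cite{HHR1,HHR2} glue these categories up to isotopy.

In all these constructions the geometry comes first and the category is defined through a chart. This leaves two questions.
\begin{enumerate}
\item Which intrinsic properties of a category force a symplectic space to exist behind it?
\item How much of the geometry does the category remember?
\end{enumerate}
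Moduli spaces of sheaves usually have positive dimension, so the answers should not assume that critical points are isolated.

\subsection{In this paper}
We treat both questions through the centre $Z(\cC)$ of a category $\cC$, that is, its $\mathbb E_2$-algebra of Hochschild cochains.

We call a $2$-periodic category \emph{diagonally generated} if it is proper and Calabi--Yau, if its Hochschild cohomology is noetherian and local, and if the diagonal bimodule, cut down by generators of the maximal ideal, is a compact generator of all bimodules (Definition~\ref{def:dg}). These conditions mention no space and no function. They hold for the category $\MF_0(f)$ of matrix factorizations supported at a critical point of an arbitrary function.

On the geometric side, consider $\C[[x_1,\dots,x_n]][\xi_1,\dots,\xi_n]$ with $\xi_i$ odd, and its standard odd Poisson bracket. A \emph{Hamiltonian} is an even element $\Theta$ of order at least three with $\{\Theta,\Theta\}=0$. We write $P_\Theta$ for this Poisson algebra with differential $\{\Theta,-\}$. When $\Theta=f(x)$, it is the algebra of functions on the derived critical locus of $f$, graded modulo $2$.

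\begin{theoremnonumber}[see Theorem~\ref{thm:main}]
Let $\cC$ be a diagonally generated category, and let $R$ be its even Hochschild cohomology ring.
\begin{itemize}
\item There is a Hamiltonian $\Theta$, canonical up to symplectomorphism, such that $Z(\cC)\simeq P_\Theta$.
\item The Hamiltonian determines $\cC$ up to tensor product with modules over the Clifford algebra on one generator.
\item For $f=\Theta|_{\xi=0}$ there is a finite surjection $\Crit(f)\to\Spec R$.
\item If $\dim R\le1$, then $\cC$ is equivalent to $\MF_0(f)$ or to $\MF_0(f+y^2)$.
\item If $\cC=\MF_0(g)$ with $g$ of order at least three, then $\Theta=g$.
\end{itemize}
\end{theoremnonumber}

Formality of the operad $\mathbb E_2$ turns the centre into a dg Poisson algebra. The difficulty is to prove that this algebra is symplectic. A priori its cotangent complex has infinite rank, and in the $2$-periodic setting no degree argument bounds it. We solve this with a criterion (Theorem~\ref{thm:criterion}): a Poisson algebra is finite-dimensional and symplectic at a point as soon as the two-sided fibre of its enveloping algebra is a line.

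The last assertion of the theorem shows that $\MF(f)$ determines $f$ up to coordinate changes and Kn\"orrer periodicity (Corollary~\ref{cor:potential}). It also gives a converse to the gluing problem.

\begin{theoremnonumber}[see Theorem~\ref{thm:dcrit}]
Let $X$ be a reduced Deligne--Mumford stack of finite type. Let $\cD$ be a sheaf of $2$-periodic categories on $X$ that is \'etale locally equivalent to a sheaf of matrix factorizations. Then $\cD$ determines a d-critical stack with reduction $X$, and every local presentation of $\cD$ by matrix factorizations is a critical chart for it.
\end{theoremnonumber}

The transition equivalences of $\cD$ are arbitrary here, and need not come from changes of coordinates. So the d-critical structure, from which \cite{BBDJS,BJM} build the cohomological and motivic invariants once an orientation is chosen, is encoded in any strict gluing of the categories.

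\begin{remark}[Earlier work]
For an isolated singularity, Dyckerhoff \cite{Dy} computes the Hochschild cohomology of $\MF(f)$ and relates the Taylor coefficients of $f$ to the $A_\infty$-algebra of the residue field. Hua--Keller \cite{HK} and Kalck \cite{Ka} classify the $\mathbb Z$-graded singularity categories of isolated hypersurface singularities, using the Mather--Yau theorem. For non-isolated singularities, Hochschild cohomology is computed by Lin--Pomerleano \cite{LP} and Preygel \cite{Pr}. All these results start from a given function.

Our generation condition is of the same kind as the one that characterizes complete intersections among commutative rings \cite{BILP}; see \cite{BIS} for a noncommutative version. Two of our arguments are modelled on rational homotopy theory. Lemma~\ref{lem:rank} resembles the finiteness theorem for the radical of the homotopy Lie algebra \cite{FHJLT}. Theorem~\ref{thm:main}(c) resembles Halperin's theorem on pure models \cite{Ha}.
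\end{remark}

We do not address the existence of gluings, and we do not determine which Hamiltonians occur in higher dimension.

\begin{openquestion}
Suppose $\dim R\ge2$. Can the terms of $\Theta$ of positive degree in $\xi$ always be removed by a symplectomorphism? The obstructions lie in the even Koszul homology of the partial derivatives of $f$.
\end{openquestion}

\subsection{Outline}
Section~\ref{sec:cat} translates diagonal generation into a statement about modules over the centre, and checks it for matrix factorizations. Sections~\ref{sec:crit} and~\ref{sec:darboux} concern Poisson algebras only. The first proves the non-degeneracy criterion, and the second constructs Darboux coordinates and proves their uniqueness. The main theorems are proved in Section~\ref{sec:main}.

\subsection{Conventions and notations}

\begin{notations}
We work over $\C$.
\begin{enumerate}
\item Complexes are $\mathbb Z/2$-graded, or equivalently are modules over $\C[\beta^{\pm1}]$ with $\beta$ of degree $2$. They form the $\infty$-category $\Vect$. The shift is $\Pi$, the linear dual is $(-)^*$, and $H$ is total cohomology. Signs written $\pm$ follow the Koszul rule.
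\item A \emph{category} is a presentable $\Vect$-linear $\infty$-category, and functors preserve colimits. For $\cC=\Mod_A$, the monoidal category $\End(\cC)$ is that of $A$-bimodules. Its unit is the diagonal $\Delta$.
\item A \emph{cdga} is a $\mathbb Z/2$-graded commutative dg algebra. A \emph{Poisson algebra} is a cdga with an odd Poisson bracket. A \emph{point} is a morphism of cdgas to $\C$.
\item A cdga is \emph{Sullivan} if it equals $\Sym V$, where $V$ has a well-ordered basis and each $dv$ is a polynomial in earlier generators.
\item A \emph{symplectomorphism} is a continuous even Poisson automorphism of $\C[[x]][\xi]$. We put $\Jac(f)=\C[[x]]/(\partial_1f,\dots,\partial_nf)$. We use the notation $P_f$ also when $f$ has order two.
\end{enumerate}
\end{notations}

\subsection{Reminders on centres}

\begin{reminders}\label{rem:centre}
We use the following results.
\begin{enumerate}
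\item The centre $Z=Z(\cC)$ is the $\mathbb E_2$-algebra of endomorphisms of $\Delta$. There is a monoidal functor $\Phi\colon\Mod_Z\to\End(\cC)$ that sends $Z$ to $\Delta$ and is fully faithful on perfect modules \cite[\S4.8.5, \S5.3]{Lu}. For $\cC=\Mod_A$, the centre is the Hochschild complex $C^*(A,A)$ with its brace structure \cite{DTT,Th}.
\item The category of operadic $\mathbb E_2$-modules over $Z$ is the Drinfeld centre of the monoidal category $\Mod_Z$ \cite{Fr}.
\item We fix a quasi-isomorphism from the operad of homotopy Gerstenhaber algebras to the brace operad that is compatible with twisting by Maurer--Cartan elements \cite[Thm.~1.1]{DW}. It identifies $\mathbb E_2$-algebras with Poisson algebras, and operadic $\mathbb E_2$-modules with Poisson modules. It preserves underlying complexes, and products and module structures on cohomology. Units need no separate treatment, by \cite[5.4.4.5]{Lu}. We speak of a \emph{Poisson model} of $Z$.
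\item Let $P$ be a cdga such that $H^{\rm ev}P$ is noetherian and local with residue field $\C$, and $H^{\rm odd}P$ is finite over it. Then $P$ has a point, and it is unique up to homotopy \cite[Thm.~1.2]{Ma}.
\item Suppose the cohomology of a cdga or $\mathbb E_2$-algebra $Z$ is as in (d), with maximal ideal $\m\subset H^{\rm ev}Z$. Let $r=(r_1,\dots,r_c)$ generate an $\m$-primary ideal, and write $N\kos r$ for the iterated cone of the $r_i$ on a module $N$. A module is \emph{torsion} if its cohomology is $\m$-power torsion. The object $Z\kos r$ is a compact generator of the torsion modules. The projection onto them is the tensor product with the stable Koszul complex
\[
\Gamma_Z=\bigotimes\nolimits_i\operatorname{fib}\bigl(Z\to Z[r_i^{-1}]\bigr).
\]
Derived $\m$-completeness depends only on cohomology. A map of derived complete modules is an equivalence if it becomes one after tensoring with $\Gamma_Z$. See \cite[Ch.~7]{SAG}.
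\end{enumerate}
\end{reminders}

\section{Diagonally generated categories}\label{sec:cat}

\subsection{Modules over the centre}

\begin{definition}\label{def:dg}
A non-zero category $\cC=\Mod_A$ with centre $Z$ is \emph{diagonally generated} if the following hold.
\begin{itemize}
\item[(D1)] $H(A)$ is finite-dimensional, and the bimodule $A^*$ is equivalent to $A$ or to $\Pi A$.
\item[(D2)] $R=H^{\rm ev}Z$ is a noetherian local ring with residue field $\C$, and $H^{\rm odd}Z$ is a finite $R$-module.
\item[(D3)] $\Delta\kos r$ is a compact generator of $\End(\cC)$, where $r$ generates an $\m$-primary ideal of $R$.
\end{itemize}
\end{definition}

Condition (D3) does not depend on $r$, since all the objects $Z\kos r$ generate the same thick subcategory.

\begin{lemma}\label{lem:morita}
A non-zero category $\cC=\Mod_A$ is an invertible $(\End(\cC),\Vect)$-bimodule. In particular the Drinfeld centre of $\End(\cC)$ is $\Vect$, and every $\End(\cC)$-module category is $\cC\otimes\cE$ for a unique category $\cE$.
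\end{lemma}

\begin{proof}
We have $\cC\otimes\cC^\vee=\End(\cC)$. Hence the evaluation $\cC^\vee\otimes_{\End(\cC)}\cC\to\Vect$ becomes an equivalence after applying $\cC\otimes-=\Mod_A(-)$.

This operation is conservative. Indeed, the unit and counit of an adjunction induced on $A$-modules are computed on underlying objects, and every object $e$ is a retract of the object underlying $A\otimes e$. So the evaluation is an equivalence.
\end{proof}

\begin{proposition}\label{prop:torsion}
Let $\cC$ be diagonally generated.
\begin{enumerate}
\item $\Phi$ restricts to a monoidal equivalence from torsion $Z$-modules, with unit $\Gamma_Z$, to $\End(\cC)$.
\item $Z$ is derived $\m$-complete.
\item The functor $N\mapsto\Gamma_Z\otimes N$ is an equivalence from $\Vect$ to torsion operadic $\mathbb E_2$-modules over $Z$.
\item $H(\Gamma_Z)^*$ is a free $H(Z)$-module of rank one.
\end{enumerate}
\end{proposition}

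\begin{proof}
The functor $\Phi$ is fully faithful on perfect modules and sends the compact generator $Z\kos r$ to a compact generator. It therefore restricts to an equivalence on torsion modules. Each $\Delta[r_i^{-1}]$ is right orthogonal to $\Delta\kos r$, hence zero. So $\Phi(\Gamma_Z)\simeq\Delta$, which proves (a). Then $Z=\End(\Delta)\simeq\End_Z(\Gamma_Z)$, and the last term is the completion of $Z$. This proves (b).

Write $\mathcal H=\Mod_Z$, and let $\mathcal I$ be its ideal of torsion modules. The projection $\mathcal H\to\mathcal I$ is monoidal and $\mathcal I\otimes_{\mathcal H}\mathcal I\simeq\mathcal I$. By Reminders~\ref{rem:centre}(b), torsion operadic modules form the category of bimodule functors
\[
\Fun_{\mathcal H|\mathcal H}(\mathcal H,\mathcal I)\simeq\Fun_{\mathcal I|\mathcal I}(\mathcal I,\mathcal I).
\]
This is the Drinfeld centre of $\mathcal I$. So (c) follows from (a) and Lemma~\ref{lem:morita}.

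For (d), write $\Gamma_Z=\colim G_j$ with $G_j$ the dual of $Z\kos(r_1^j,\dots,r_c^j)$. By (D1) the Serre functor of $A\otimes A^{\rm op}$ is the identity. Thus $H\RHom(\Delta,\Phi G_j)$ and $H\RHom(\Phi G_j,\Delta)$ are dual finite-dimensional spaces, naturally in both arguments. We obtain $H(Z)$-linear isomorphisms
\[
H(\Gamma_Z)^*=\lim_j\bigl(H\RHom(\Delta,\Phi G_j)\bigr)^*=\lim_jH\RHom(\Phi G_j,\Delta)=H(Z).
\]
There is no $\lim^1$ term because the spaces are finite-dimensional.
\end{proof}

\begin{corollary}\label{cor:twist}
Let $\cC$ and $\cC'$ be diagonally generated, with equivalent centres. Then $\cC'\simeq\cC$ or $\cC'\simeq\cC\otimes\Mod_{\Cl_1}$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:torsion}(a) the monoidal categories $\End(\cC)$ and $\End(\cC')$ are equivalent. Applying Lemma~\ref{lem:morita} to both gives $\cC'\simeq\cC\otimes\cE=\Mod_A(\cE)$ with $\cE$ invertible.

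The forgetful functor $\Mod_A(\cE)\to\cE$ has the conservative, colimit-preserving right adjoint $A^*\otimes-$. It therefore preserves compact generators, and $\cE=\Mod_B$ for some algebra $B$. This algebra is Azumaya by \cite[Thm.~3.15]{AG}.

By the K\"unneth formula $H(B)$ is a finite-dimensional central simple superalgebra. Passing to the summand cut out by a primitive idempotent, we may assume that $H(B)$ is $\C$ or $\Cl_1$. These algebras are separable, so $B$ is formal.
\end{proof}

\subsection{The case of matrix factorizations}

\begin{construction}
Let $O=\C[[x_1,\dots,x_n]]$, and let $f\in O$ have order at least two. We allow $f=0$. Write $f=\sum x_iw_i$. The stabilized residue field is the factorization
\[
E=O[\theta_1,\dots,\theta_n],\qquad \mathsf d=\sum x_i\frac{\partial}{\partial\theta_i}+w_i\theta_i,
\]
with $\theta_i$ odd. Put $A_f=\End_O(E)$ and $\MF_0(f)=\Mod_{A_f}$.

The compact objects of $\MF_0(f)$ are the summands of matrix factorizations supported at the origin \cite{Dy,Or}. Moreover $\MF_0(f+y^2)\simeq\MF_0(f)\otimes\Mod_{\Cl_1}$.
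\end{construction}

\begin{proposition}\label{prop:MF}
The category $\MF_0(f)$ is diagonally generated, with $A_f^*\simeq\Pi^nA_f$. The algebra $P_f$ is a Poisson model of its centre.
\end{proposition}

\begin{proof}
Write $A=A_f$ and $E_0=E\otimes_O\C$, and let $\epsilon\in E_0^*$ take the constant coefficient. Since $E$ resolves the residue field, $a\mapsto\epsilon a$ is a quasi-isomorphism of right modules $A\to E_0^*$ \cite[\S4]{Dy}.

So $A$ has finite-dimensional cohomology, and $A\simeq\Pi^nA\otimes_OH^n_{(x)}(O)$. Matlis duality and the supertrace pairing give
\[
A^*\simeq\Pi^n\Hom_O(A,O)\simeq\Pi^nA.
\]
This is (D1).

\emph{Formality.} Let $D$ be the $\mathbb Z$-graded brace algebra of polydifferential operators on $O$, with multiplication $\mu$. As a homotopy Gerstenhaber algebra it is quasi-isomorphic to $O[\xi]$ \cite{Ta,CV}. Extend scalars to $\C[\beta]$ and twist by the Maurer--Cartan element $\beta f$. For degree reasons all the resulting sums are finite, and the quasi-isomorphism preserves $\beta f$.

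By Reminders~\ref{rem:centre}(c), the twisted structure on $D[\beta]$ is the brace structure for the curved multiplication $\mu+\beta f$. Invert $\beta$ and call the result $D_f$. Then $P_f$ is a Poisson model of $D_f$. The Hochschild--Kostant--Rosenberg map $P_f\to D_f$ is an $O$-linear quasi-isomorphism of complexes, by the same finite filtration.

\emph{Comparison.} We use the map of \cite{Se}. Extend a polydifferential operator to matrices over $O$ by multiplying the matrix factors in order. Then insert copies of $\mathsf d$ among its arguments in all possible ways. Both operations commute with braces. Since $\mathsf d^2=f$, their composite takes $\mu+f$ to $\mu+[\mathsf d,-]$; this fixes our sign convention for curvature. We obtain a morphism of brace algebras $D_f\to C^*(A,A)$.

The composite $P_f\to C^*(A,A)$ is an $O$-linear map between complexes whose terms are products of copies of $O$. It is thus enough to show that it is a quasi-isomorphism modulo $(x)$. The reduction of the target is
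\[
C^*(A,\End_\C E_0)=\RHom_{A^{\rm op}}(E_0^*,E_0^*),
\]
and evaluation at $\epsilon$ identifies it with $E_0^*$.

The monomial $\xi_{i_1}\cdots\xi_{i_j}$ goes to $\epsilon$ times the antisymmetrized product of the operators
\[
(\partial_i\mathsf d)(0)=\frac{\partial}{\partial\theta_i}+\sum_l(\partial_iw_l)(0)\,\theta_l .
\]
Up to sign and terms of lower degree, this is the functional dual to $\theta_{i_1}\cdots\theta_{i_j}$. These functionals form a basis, so $D_f\simeq Z(\MF_0(f))$.

\emph{The remaining axioms.} The cohomology of $P_f$ is the Koszul homology of the $\partial_if$. This gives (D2), and shows that $x_1,\dots,x_n$ generate an $\m$-primary ideal. Finally $\Delta\kos x\simeq E_0\otimes E_0^*$. The second factor is free of rank one, and by (D1) so is the first, up to shift. This gives (D3).
\end{proof}

\section{A non-degeneracy criterion for Poisson algebras}\label{sec:crit}

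In this section $P=\Sym V$ is a Poisson algebra whose underlying cdga is Sullivan, and $z$ is a point of $P$. After translating the generators we assume $z(V)=0$. No finiteness is assumed.

Let $d_1$ be the linear part of the differential. The \emph{cotangent space} is $L=H(V,d_1)$. It carries the odd bilinear form
\[
b(v,w)=z\{v,w\}.
\]
We say that $P$ is \emph{symplectic at $z$} if $L$ is finite-dimensional and $b$ is non-degenerate on $L$.

\subsection{The enveloping algebra}

\begin{notations}
The module $\cL=\Pi\Omega^1_P$ is a dg Lie algebroid, with anchor $\rho(\Pi da)=\{a,-\}$. Poisson modules are the dg modules over its enveloping algebra $U$.

The Poincar\'e--Birkhoff--Witt filtration has $\gr U=\Sym_P\cL$. So $U$ is semifree over $P$ on either side. Put
\[
\delta=U\otimes_P\C,\qquad \delta^r=\C\otimes_PU,\qquad J=(\delta^r)^*=\Hom_P(U,\C).
\]
Both $\delta$ and $\delta^r$ have an increasing filtration $F_\bullet$ with associated graded $\Sym\Pi V$.

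The coproduct of $U$ makes $\delta^r$ a cocommutative coalgebra. Hence $J$ is a cdga, complete for the dual filtration $F^\bullet$. It is the Poisson module coinduced from $\C$. The algebroid $\cL$ acts on it by derivations, and $P$ acts through a map of cdgas $P\to J$. All augmentations are denoted by $\varepsilon$.
\end{notations}

\begin{theorem}\label{thm:criterion}
If $\C\Lotimes_PU\Lotimes_P\C$ has one-dimensional cohomology, then $P$ is symplectic at $z$.
\end{theorem}

The proof occupies the rest of the section. We show separately that $b$ has finite rank and that it has no kernel. For the second point, we show that a kernel would give two operators on the cohomology whose commutator is invertible.

\begin{lemma}\label{lem:Jaction}
The complex $\delta$ is a dg $J$-module extending its $P$-module structure. The ideal $F^1J$ lowers the filtration of $\delta$. The action of $\varphi\in J$ on a given element depends only on finitely many values of $\varphi$.
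\end{lemma}

\begin{proof}
Poisson modules have a tensor product over $P$, on which $\cL$ acts by the Leibniz rule. For such a module $N$, the $U$-linear map $U\otimes_PN\to N\otimes_PU$ extending $n\mapsto n\otimes1$ is bijective, as one checks on associated graded modules.

Tensoring with $\C$ gives $N\otimes_P\delta\cong U\otimes_P(N\otimes_P\C)$. For $N=J$, the augmentation therefore defines a $U$-linear map $J\otimes_P\delta\to\delta$. It is an action because $\varepsilon$ is multiplicative.

By the Leibniz rule, $\varphi\cdot(\ell_1\cdots\ell_n\otimes1)$ is a combination of subwords of $\ell_1\cdots\ell_n$. Its coefficients are the numbers $\pm\varepsilon(\ell_{i_m}\cdots\ell_{i_1}\varphi)$, formed from the omitted letters. The last two claims follow.
\end{proof}

\subsection{Vector fields on a resolution of the point}

\begin{construction}\label{con:K}
For each generator $v$, in order, adjoin a variable $y_v$ of opposite parity with $dy_v=v-c_v$. Here $c_v$ is a primitive of $dv$ in the augmentation ideal $K^+_{<v}$ of the algebra generated by the $w$ and $y_w$ with $w<v$. By induction these ideals are acyclic. We obtain a resolution $K=P\otimes\Sym W$ of $\C$, where $W$ is the span of the $y_v$. Put
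\[
B=\C\otimes_PK,\qquad T=H(B)=\Tor^P(\C,\C),\qquad M=K\otimes_P\delta.
\]
The complex $M$ computes the tensor product in Theorem~\ref{thm:criterion}. We regard $W$ as the complex of indecomposables of $B$, so that $H(W)\cong\Pi L$.

Let $\fA$ be the pullback of the Lie algebroid $\cL$ to $K$:
\[
\fA=\{(\ell,X)\in(K\otimes_P\cL)\times\Der(K)\ :\ X|_P=\rho(\ell)\}.
\]
It is a dg Lie algebra that acts on $K\otimes_PN$ for every Poisson module $N$. Reducing coefficients along $\varepsilon\colon K\to\C$ gives a map of short exact sequences of complexes
\[
\begin{array}{ccccccccc}
0&\to&\Der_P(K)&\to&\fA&\to&K\otimes_P\cL&\to&0\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&W^*&\to&\fh&\to&\Pi V&\to&0.
\end{array}
\]
Here $\fh$ is the fibre product of $\Pi V$ and $\Der(K,\C)$ over $\Der(P,\C)$. The vertical maps are surjective quasi-isomorphisms. The connecting map of the lower row is $b$, up to sign. As a graded space $\fh=W^*\oplus\Pi V$.
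\end{construction}

\begin{lemma}\label{lem:section}
There is a section $s\colon\fh\to\fA$, commuting with differentials, with the following properties.
\begin{enumerate}
\item For $D\in W^*$, the element $s(D)$ is a $P$-linear derivation with
\[
s(D)y_v=D(y_v)+\sum_{w<v}\pm\,a_{vw}D(y_w).
\]
The sum is finite, and the coefficients $a_{vw}\in K^+_{<v}$ do not depend on $D$.
\item For $e_v=\Pi dv$, the image of $s(e_v)$ in $K\otimes_P\cL$ lies in $e_v+\sum_{w<v}K^+_{<v}\,e_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be either $\Omega^1_{K/P}$ or $K\otimes_P\cL$. It has a basis $n_v$ with $dn_v\in\sum_{w<v}K_{<v}n_w$, and the complex $\sum_{w<v}K^+_{<v}n_w$ is acyclic. By induction on $v$, there is then an isomorphism of dg modules $K\otimes(\C\otimes_KN)\to N$ that sends $1\otimes n_v$ into $n_v+\sum_{w<v}K^+_{<v}n_w$.

For the first module, the inverse transpose of this isomorphism defines $s$ on $W^*$ as in (a). For the second, it gives a section $\Pi V\to K\otimes_P\cL$ as in (b).

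Together with the identity of $\fh$, the latter section defines a map $\fh\to\fh\times_{\Pi V}(K\otimes_P\cL)$. The map from $\fA$ to this fibre product is a surjective quasi-isomorphism. So the lift already chosen on the subcomplex $W^*$ extends to $\fh$.
\end{proof}

Property (a) and induction on $v$ have the following consequence.
\begin{itemize}
\item[$(\ast)$] A given element of $K$ is killed by all sufficiently long words in the operators $s(D)$. Its images under the other words span a finite-dimensional space, and they depend only on finitely many coordinates $D(y_w)$ of the letters.
\end{itemize}

\subsection{The rank is finite}

\begin{lemma}\label{lem:rank}
If $b$ has infinite rank on $L$, then $M$ is acyclic.
\end{lemma}

\begin{proof}
The algebra $T$ is the cohomology of the bar construction of $P$, so it is a conilpotent commutative Hopf algebra. It is therefore the coordinate ring of a pro-unipotent supergroup $G$. Closed $P$-linear derivations of $K$ act on $T$ through $\Ext_P(\C,\C)=T^*$. This identifies
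\[
\fg=H(\Der_PK)=H(W)^*
\]
with the Lie algebra of $G$, acting by invariant vector fields.

The Lie algebra $\fg$ also acts on $H(K\otimes_P\cL)=\Pi L$. By $(\ast)$, $L$ is a union of finite-dimensional $\fg$-submodules. We view $b$ as an even map $L\to\fg$.

For cycles $D\in W^*$ and $Y,Y'\in\Pi V$, apply the differential of $\fA$ to $[sD,sY]$ and to $[sY,sY']$. The first computation shows that $b$ is $\fg$-equivariant. The second shows that $[a,a']=b(a)\cdot a'$ is skew-symmetric. Hence $L$ is a Lie superalgebra, and $b\colon L\to\fg$ is a homomorphism with central kernel.

Filter $M$ by $K\otimes_PF_n\delta$. The operator $s(D)$ preserves this filtration, and $s(Y)$ raises it by one. By Lemma~\ref{lem:section}(b), the map $Y_1\cdots Y_n\otimes t\mapsto s(Y_1)\cdots s(Y_n)t$ identifies the first page of the spectral sequence with $\Sym(\Pi L)\otimes T$. If $\partial$ is the differential of this page, then up to sign
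\[
[\partial,s(Y)]=s(bY),\qquad [s(D),s(Y)]=s(D\cdot Y).
\]
These relations determine $\partial$. They show that the first page is the Chevalley--Eilenberg chain complex of $L$ with coefficients in $T$.

Let $L'\subset L$ be a finite-dimensional $\fg$-submodule. It is a Lie subalgebra, and $\fn=b(L')$ is the Lie algebra of a finite-dimensional closed subgroup $N\subset G$. Let $q$ be the dimension of the even part of $\fn$.

As an $\fn$-module, $T$ is a direct sum of copies of $\C[N]$. The homology $H_j(\fn,\C[N])$ vanishes for $j\ne q$. Indeed, a central series reduces this to $\partial/\partial y$ acting on $\C[y]$ for a single even or odd variable $y$. The Hochschild--Serre spectral sequence of the central extension $L'\to\fn$ then gives $H_j(L',T)=0$ for $j<q$.

The form $b$ is odd, so if it has infinite rank then so does its restriction to the even part of $L$. Thus $q$ tends to infinity as $L'$ grows, and $H_j(L,T)=\colim H_j(L',T)=0$ for every $j$. The filtration is exhaustive and bounded below, so $H(M)=0$.
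\end{proof}

\subsection{Exponential coordinates}

\begin{construction}
The graded coalgebra $\delta^r$ is the union of its finite-dimensional subcoalgebras $Q$. Put
\[
\cO=\Hom(\delta^r,\Sym W)=\lim_Q\,Q^*\otimes_PK .
\]
This is a completion of $J\otimes_PK$. The differential and the action of $\fA$ by derivations extend to it by continuity.

By Lemma~\ref{lem:Jaction}, $M$ is a dg $\cO$-module, compatibly with the action of $\Der_PK$ on both. The filtration of $\delta^r$ gives a complete filtration of $\cO$ with
\[
\gr^n\cO=\Hom(\Sym^n\Pi V,B).
\]
The ideal $F^1\cO$ acts locally nilpotently on $M$.

Let $\cO_{\rm lin}=\Hom(\Sym\Pi V,\Sym W)$. It is the dg subalgebra of $(\Sym\fh)^*$ consisting of the formal functions on $\fh$ whose Taylor coefficients along $\Pi V$ are polynomial on $W^*$.
\end{construction}

\begin{lemma}\label{lem:exp}
The Taylor expansion
\[
\tau(\varphi)(h_1\cdots h_n)=\frac1{n!}\sum_{\pi\in S_n}\pm\,\varepsilon\bigl(s(h_{\pi(1)})\cdots s(h_{\pi(n)})\varphi\bigr)
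\]
is a filtered isomorphism of cdgas $\cO\to\cO_{\rm lin}$.
\end{lemma}

\begin{proof}
The map $s$ commutes with differentials and takes values in derivations. So $\tau$ is a map of cdgas to $(\Sym\fh)^*$.

Fix the letters $Y_1,\dots,Y_m\in\Pi V$, and let the other letters range over $W^*$. The operators $s(D)$ act on each quotient $Q^*\otimes_PK$. For each $Q$ there is a $Q'$ such that $s(Y_i)$ induces a map $Q'^*\otimes_PK\to Q^*\otimes_PK$. Hence all our words depend only on the image of $\varphi$ in one fixed quotient.

Now apply $(\ast)$ successively to the $m+1$ blocks of letters $s(D)$. It shows that $\tau(\varphi)(Y_1\cdots Y_m\,\cdot\,)$ is a polynomial in finitely many coordinates. Therefore $\tau$ is a continuous map to $\cO_{\rm lin}$.

The operator $s(D)$ preserves the filtration of $\cO$, and $s(Y)$ lowers it by at most one. So $\tau$ is filtered. By completeness it suffices to show that $\gr\tau$ is bijective.

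By Lemma~\ref{lem:section}(a), $\gr^0\tau$ sends $y_v$ to $y_v$ plus a polynomial in earlier variables. It is thus an isomorphism $B\to\Sym W$.

Let $p_v\in\gr^1\cO$ be dual to $e_v$. By Lemma~\ref{lem:section}(b), the value of $\gr^1\tau(p_v)$ on $e_u$ is $1$ for $u=v$ and $0$ for $u<v$. The monomials of degree $n$ in the $p_v$ form a topological basis of $\gr^n\cO$ over $B$. Order them by the multiset order, which is a well-order. In this basis $\gr^n\tau$ is semilinear over $\gr^0\tau$ and unitriangular. Each of its components involves finitely many coordinates. It is therefore bijective, by induction along the well-order.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
By Lemma~\ref{lem:rank}, $b$ has finite rank. It remains to show that its kernel is zero. Suppose not.

The linear functions in $\cO_{\rm lin}$ form a complex. It is an extension of $W$ by $(\Pi V)^*$, and its connecting map is the transpose of $b$. So there is a closed linear function whose class in $H(W)$ is non-zero. By Lemma~\ref{lem:exp} there is a closed $\varphi\in\cO$ whose image $\varphi_0\in T\cong\Sym H(W)$ is not a scalar.

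An element of $T$ that is killed by $s(D)$ for all closed $D$ has constant Taylor expansion, so it is a scalar. By $(\ast)$ there is a longest word in these operators that does not kill $\varphi_0$. After rescaling we get closed $D_1,\dots,D_j$, with $j\ge1$, such that
\[
s(D_1)\cdots s(D_j)\varphi_0=1\quad\text{in }T.
\]

Put $\psi=s(D_2)\cdots s(D_j)\varphi$. Then $s(D_1)\psi$ is cohomologous in $\cO$ to $1+\nu$, with $\nu\in F^1\cO$ closed. Since $\nu$ is locally nilpotent on $M$, the element $s(D_1)\psi$ acts invertibly on $H(M)$.

But it acts as the commutator of $s(D_1)$ with multiplication by $\psi$. On a one-dimensional space every commutator is zero. This is a contradiction.
\end{proof}

\section{Darboux coordinates}\label{sec:darboux}

Let $V$ be a graded space, possibly of infinite dimension, and let $\widehat P=\prod_j\Sym^jV$. We consider continuous dg Poisson structures on $\widehat P$ whose differential vanishes at the origin. The completion at $z$ of an algebra as in Section~\ref{sec:crit} is an example. The objects $d_1$, $L$ and $b$ are defined as before.

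\begin{construction}\label{con:gauge}
Consider the Lie superalgebra of polyvector fields
\[
\fP=\prod_{k\ge1,\ j+k\ge2}\Hom(\Sym^kV,\Sym^jV).
\]
It is graded by the \emph{weight} $j+k-2$. The sum of the differential and the bracket is an odd element $\sigma$ with $[\sigma,\sigma]=0$. Its part of weight zero is $\sigma^0=d_1+b$.

A general odd solution of $[\sigma,\sigma]=0$ is a homotopy Poisson structure. Such structures are governed by an operad that is quasi-isomorphic to the Poisson operad \cite{Me}.

Let $\fG_0$ be the semidirect product of $\mathrm{GL}(V)$ with the additive group of even constant bivectors. Let $\fG$ be the semidirect product of $\fG_0$ with the exponential of the even part of $\fP^{>0}$. This group acts on $\fP$. Discarding polyvectors with $k\ge2$ associates with each $g\in\fG$ a continuous algebra automorphism $\bar g$ of $\widehat P$.

The map $\bar g$ underlies an equivalence of homotopy Poisson algebras from $\sigma$ to $g\sigma$. This is clear for coordinate changes. If $\bar g=1$, then $g=\exp\lambda$ with $\lambda$ of degree $k\ge2$, and $\exp(t\lambda)$ defines a structure over $\C[t,dt]$ joining the two.
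\end{construction}

\begin{proposition}\label{prop:normal}
Suppose that $L$ is finite-dimensional and $b$ is non-degenerate.
\begin{enumerate}
\item There are a Hamiltonian $\Theta$ and a continuous map of cdgas $p\colon\widehat P\to P_\Theta$ that is an isomorphism on cotangent spaces and underlies an equivalence of Poisson algebras.
\item The pair $(\Theta,H(p))$ constructed in the proof is independent of all choices, up to symplectomorphism. We call it the \emph{normal form}.
\item The normal form is preserved by a continuous Poisson map $\widehat P'\to\widehat P$ that induces a surjective quasi-isomorphism $V'\to V$.
\item Let $P$ be as in Section~\ref{sec:crit}. Then homotopic points of $P$ have the same normal form, compatibly with the maps from $H(P)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Split the complex $V$ as $L\oplus V_0$ with $V_0$ acyclic. The difference between $b$ and its restriction to $L$ is exact. After acting by a constant bivector, we may therefore assume $\sigma^0=d_1+\pi_0$, where $\pi_0$ is the standard bivector in a basis $x,\xi$ of $L$.

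Let $\mathfrak{ham}$ be the Lie algebra of Hamiltonian vector fields of the elements of $\C[[x]][\xi]$ of order at least three, with zero differential. We claim that
\begin{equation}\label{eq:ham}
\mathfrak{ham}\longrightarrow(\fP^{>0},[\sigma^0,-])
\end{equation}
is a quasi-isomorphism in each weight. In a fixed weight the filtration by $k$ is finite. Taking cohomology for $d_1$ replaces $V$ by $L$. The bivector $\pi_0$ then identifies what is left with the de Rham complex of $\C[x,\xi]$ in degrees at least one. The cohomology of that complex consists of the exact $1$-forms, which proves the claim.

By the filtered Goldman--Millson theorem \cite{DR}, the map \eqref{eq:ham} induces an equivalence of Maurer--Cartan spaces. So the $\fG$-orbit of $\sigma$ contains an element
\[
d_1+\pi_0+\{\Theta,-\}.
\]
For this structure, setting $V_0$ to zero is a Poisson quasi-isomorphism onto $P_\Theta$.

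(b) Let $g\in\fG$ carry one such element $\sigma$ to another one, $\sigma'$. After a linear change of variables they use the same splitting and have the same part $\sigma^0$ of weight zero. The component $g_0\in\fG_0$ of $g$ fixes $\sigma^0$.

Let $\alpha$ be odd of weight zero, with $[\sigma^0,\alpha]$ nilpotent. Then $\exp[\sigma,\alpha]$ fixes $\sigma$ and acts trivially on cohomology. Its component in $\fG_0$ is $\exp[\sigma^0,\alpha]$. We may multiply $g$ by such elements on the right, and by their analogues for $\sigma'$ on the left.

The linear part of $g_0$ is a chain automorphism of $L\oplus V_0$ whose $L$-block is invertible. It factors as $(1+u)\,g_{\rm diag}\,(1+u')$. Here $g_{\rm diag}$ is block diagonal, and $u\colon L\to V_0$ and $u'\colon V_0\to L$ are chain maps. Both $u$ and $u'$ are null-homotopic, so the multiplications above remove them.

The factor $g_{\rm diag}$ acts on normal forms by a linear symplectomorphism of $L$, so we may remove it too. What remains of $g_0$ is a $d_1$-closed constant bivector. It has the form $[\sigma^0,\alpha]$, because $\pi_0$ is non-degenerate on $L$. Hence we may assume $g_0=1$.

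By the equivalence of Maurer--Cartan spaces, $g$ is now homotopic to the exponential of an element of $\mathfrak{ham}$. This is a symplectomorphism taking $\Theta$ to $\Theta'$, and it induces the same map on cohomology as $g$.

(c) Choose coordinates in which the map is induced by the projection of a sum of complexes $V'=V\oplus V''$ onto $V$. The kernel $I$ of the map is a dg Poisson ideal.

Let $\fP_I$ consist of the polyvectors that take values in $I$ as soon as one argument lies in $I$. It is a Lie subalgebra containing $\sigma'$, and it surjects onto $\fP$. The kernel of this surjection is acyclic for $d_1$, since each of its factors involves $V''$.

The elements $\sigma'$ and $\sigma+d_1|_{V''}$ are two lifts of $\sigma$. They have the same part of weight zero, as $b$ vanishes on $V''$. By \cite{DR} they are gauge equivalent over $\sigma$. The second lift visibly has the same normal form as $\sigma$.

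(d) Let $h\colon P\to\C[t,dt]$ be a homotopy. Use the generators $v-h(v)$ of $P[t,dt]$. In these coordinates the sum of the differential and the bracket is
\[
d_t+\sigma(t)+dt\,\lambda(t),
\]
where $\sigma(t)$ is the structure at the point $h_t$ and $\lambda(t)\in\fP$. The structure equation gives $\dot\sigma=\pm[\lambda,\sigma]$.

Since $P$ is Sullivan, the linear vector field in $\lambda(t)$ is strictly triangular. The time-ordered exponential of $\lambda$ is therefore defined: each of its components, evaluated on given generators, is polynomial in $t$. At $t=1$ it is an element of $\fG$ taking $\sigma(0)$ to $\sigma(1)$. Taylor expansion over $\C[t,dt]$ gives a homotopy between the two maps from $P$. We conclude by (b).
\end{proof}

\section{Recovering the critical locus}\label{sec:main}

\subsection{The Darboux theorem}

We can now state and prove the main result.

\begin{theorem}\label{thm:main}
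Let $\cC$ be a diagonally generated category, and put $R=H^{\rm ev}Z(\cC)$.
\begin{enumerate}
\item There is a Hamiltonian $\Theta$ such that $P_\Theta$ is a Poisson model of $Z(\cC)$. The Hamiltonian and the isomorphism $HZ(\cC)\cong H(P_\Theta)$ are canonically attached to $\cC$, up to symplectomorphism.
\item A diagonally generated category with the same Hamiltonian is equivalent to $\cC$ or to $\cC\otimes\Mod_{\Cl_1}$.
\item Put $f=\Theta|_{\xi=0}$. Setting $\xi=0$ defines a finite ring homomorphism $R\to\Jac(f)$ with nilpotent kernel.
\item If $\dim R\le1$, then $\cC\simeq\MF_0(f)$ or $\cC\simeq\MF_0(f+y^2)$.
\item Suppose $\cC=\MF_0(g+q)$, where $g$ has order at least three and $q$ is a non-degenerate quadratic form in further variables. Then $\Theta=g$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Choose a Poisson model $P$ of $Z=Z(\cC)$ that is obtained by attaching free cells. As a commutative algebra it is free on the Lie words in the cells. Ordering these words by their multisets of letters shows that it is Sullivan. Choose a point $z$, using Reminders~\ref{rem:centre}(d). We use the notation of Section~\ref{sec:crit}.

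\emph{Step 1: torsion modules.} By Proposition~\ref{prop:torsion}(c) and formality, the category of torsion Poisson modules is equivalent to $\Vect$. Its generator has cohomology $H(\Gamma_Z)$.

The stable Koszul complex $\Gamma=\Gamma_P$ is a torsion Poisson module, because localizations of $P$ are Poisson algebras. Since $\C\Lotimes_P\Gamma=\C$ is one-dimensional, $\Gamma$ is this generator up to shift. By Proposition~\ref{prop:torsion}(d), there is then an equivalence of $P$-modules
\begin{equation}\label{eq:gor}
\Gamma^*\simeq P\quad\text{up to shift.}
\end{equation}

\emph{Step 2: the map $P\to J$ is a quasi-isomorphism.} Since $J$ is coinduced,
\[
\RHom_U(\Gamma,\Gamma\otimes_PJ)=\RHom_U(\Gamma,J)=\RHom_P(\Gamma,\C)=\C .
\]
A generator is given by the composite $\Gamma\to P\to J$. By Step 1, the map $\Gamma\to\Gamma\otimes_PJ$ is therefore an equivalence.

The module $P$ is derived complete by Proposition~\ref{prop:torsion}(b). So is $J$, being dual to the torsion module $\delta^r$. Hence $P\simeq J$.

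\emph{Step 3: $P$ is symplectic at $z$.} By Step 2 and \eqref{eq:gor} we have, up to shift,
\[
(\delta^r\Lotimes_P\C)^*=\RHom_P(\C,J)\simeq\RHom_P(\C,\Gamma^*)=(\C\Lotimes_P\Gamma)^*=\C .
\]
So Theorem~\ref{thm:criterion} applies.

\emph{Step 4: completion.} The map $P\to J$ extends to a filtered map $\widehat P\to J$. On the $n$-th graded piece it is the map $\Sym^nV\to(\Sym^n\Pi V)^*$ induced by $b$. This is a quasi-isomorphism by Step 3. Hence $\widehat P\simeq J$, and the Poisson map $P\to\widehat P$ is a quasi-isomorphism. Proposition~\ref{prop:normal}(a) now gives $\Theta$.

The normal form does not depend on $z$, by Reminders~\ref{rem:centre}(d) and Proposition~\ref{prop:normal}(d). Any two models $P$ receive surjective quasi-isomorphisms from a third one. These induce surjective quasi-isomorphisms on indecomposables, because the algebras are Sullivan. So by Proposition~\ref{prop:normal}(c), the normal form does not depend on $P$ either.

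(b) This is Corollary~\ref{cor:twist}.

(c) The ring $\Jac(f)$ is the quotient of $P_\Theta$ by the ideal generated by the odd elements and their differentials. An even element of this ideal has the form $dh+\nu$, with $\nu$ in the ideal generated by the odd elements. The element $\nu$ is nilpotent. So the kernel of $R\to\Jac(f)$ is nilpotent.

For finiteness, we first note that $\delta$ is a torsion Poisson module. By Steps 1 and 3 it is equivalent to $\Gamma$, up to shift. Therefore, up to shift,
\[
P\kos r\simeq\Gamma\kos r\simeq\colim_n\,(F_n\delta)\kos r .
\]
The left side is a compact $P$-module, so it is a retract of one term of the colimit. As $L$ is finite-dimensional, it follows that $P\kos r$ lies in the thick subcategory generated by the $P$-module $\C$.

The ring $R$ is complete, so it suffices to show that $\Jac(f)/(r)$ is Artinian. If it is not, there is a non-constant local homomorphism $\Jac(f)\to\C[[t]]$ that kills $r$. Let
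\[
\gamma\colon P\to P_\Theta\to\C[[t]]
\]
be the composite. Then $\C[[t]]\otimes_P(P\kos r)$ is a non-zero finite free $\C[[t]]$-module with zero differential. By the previous paragraph and $t$-adic completion, it lies in the thick subcategory generated by the completion $B[[t]]$ of $\C[[t]]\otimes_PK$. We obtain a contradiction by showing that a power of $t$ is exact in the cdga $B[[t]]$.

Write $\gamma=z+t^N\eta$ modulo $t^{N+1}$, where $N\ge1$ is the order of the arc. Then $\eta$ is a closed derivation with non-zero class in $L^*$. The differential of $B[[t]]$ has the form
\[
d_B+t^N\partial_\eta+O(t^{N+1}).
\]
On $T$, the operator $\partial_\eta$ is the connecting map for the self-extension of $\C$ defined by $\eta$. It is thus the transpose of multiplication by the non-zero class $[\eta]\in\Ext_P(\C,\C)=T^*$.

The ring $T^*$ is local, so the kernel of this multiplication lies in the augmentation ideal. Dually, $1\in T$ lies in the image of $\partial_\eta$. Hence there is $h\in B[[t]]$ with $dh=t^N(1+tc)$ for some $c$. The element $1+tc$ is closed and invertible, so $t^N$ is exact.

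(d) By (c) we have $\dim\Jac(f)\le1$. Hence the Koszul homology $H_j(\partial_1f,\dots,\partial_nf)$ vanishes for $j\ge2$.

Write $\Theta=f+\Theta_{2k}+\cdots$, where $\Theta_{2k}$ is the first term of positive degree $2k$ in $\xi$. The equation $\{\Theta,\Theta\}=0$ gives $\{f,\Theta_{2k}\}=0$. So $\Theta_{2k}=\{f,h\}$ with $h$ of degree $2k+1$ in $\xi$.

The derivation $\{h,-\}$ raises the degree in $\xi$ by $2k$. With the appropriate sign, its exponential is a symplectomorphism that removes $\Theta_{2k}$. After finitely many steps $\Theta=f$. We conclude by Proposition~\ref{prop:MF} and Corollary~\ref{cor:twist}.

(e) By Proposition~\ref{prop:MF} we may choose $P$ with a surjective quasi-isomorphism $P\to P_{g+q}$, and take for $z$ the origin.

We have $\C[[x]]\Lotimes_{\C[x]}\C=\C$. So the derived cotangent complex of $P_{g+q}$ at the origin is spanned by the differentials of the coordinates. Hence Proposition~\ref{prop:normal}(c) applies to $\widehat P\to P_{g+q}$.

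In $P_{g+q}$, the variables of $q$ and their conjugates span an acyclic linear factor. Acting by a constant bivector in these variables removes their bracket. The normal form is therefore $g$, with $p$ the projection $P_{g+q}\to P_g$.
\end{proof}

\begin{corollary}\label{cor:potential}
Let $f$ and $g$ be power series of order at least two, in $n$ and $m\ge n$ variables. Their critical loci are arbitrary. The following are equivalent.
\begin{enumerate}
\item The idempotent completions of $\MF(f)$ and $\MF(g)$ are equivalent as $2$-periodic dg-categories.
\item $\MF_0(f)\simeq\MF_0(g)$.
\item The number $m-n$ is even, and a formal change of coordinates takes $g$ to $f+x_{n+1}^2+\dots+x_m^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
The objects supported at the origin are those whose endomorphisms have finite-dimensional cohomology. So (a) implies (b).

Assume (b). By the splitting lemma we may write $f=f'+q$ and $g=g'+q'$ as in Theorem~\ref{thm:main}(e). That theorem gives a symplectomorphism taking $f'$ to $g'$. Its reduction modulo odd elements is a change of coordinates taking $f'$ to $g'$.

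Comparing Serre functors gives $\Pi^n\Delta\simeq\Pi^m\Delta$, by Proposition~\ref{prop:MF}. An odd Hochschild class has square zero, so it is not invertible. Hence $m-n$ is even, and (c) holds.

Finally, (c) implies (a) by Kn\"orrer periodicity \cite{Kn,Pr}.
\end{proof}

\subsection{The d-critical structure of a gluing}

\begin{reminders}
Let $Y$ be a closed subscheme of a smooth scheme $U$, with ideal $I$. Joyce \cite{Jo} shows that the sheaf
\[
\mathcal S_Y=\ker\bigl(d\colon\mathcal O_U/I^2\to\Omega^1_U/I\Omega^1_U\bigr)
\]
does not depend on the embedding and satisfies \'etale descent. A \emph{d-critical structure} is a section $s$ of $\mathcal S_Y$ that locally has the form $f+I^2$, with $Y=\Crit(f)$ and $f$ vanishing on $Y_{\rm red}$. Such a pair $(U,f)$ is a \emph{critical chart}.
\end{reminders}

\begin{definition}
Let $X$ be a reduced Deligne--Mumford stack of finite type, and let $\cD$ be a sheaf of categories on its small \'etale site. A \emph{presentation} of $\cD$ consists of:
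\begin{itemize}
\item an \'etale map $S\to X$, with $S$ affine;
\item a function $f$ on a smooth affine scheme $U$ that vanishes on $\Crit(f)_{\rm red}$, and an isomorphism $S\cong\Crit(f)_{\rm red}$;
\item an equivalence of $\cD|_S$ with the sheaf of big categories of matrix factorizations $\MF^\infty(U,f)$ of \cite{HHR2}.
\end{itemize}
We call $\cD$ a \emph{gluing} if $X$ is covered by presentations.
\end{definition}

\begin{theorem}\label{thm:dcrit}
Let $\cD$ be a gluing on $X$. There is a canonical d-critical Deligne--Mumford stack $(\widetilde X,s)$ with $\widetilde X_{\rm red}=X$, such that every presentation of $\cD$ is canonically a critical chart of $(\widetilde X,s)$.
\end{theorem}

\begin{proof}
For a closed point $x$ of an \'etale neighbourhood $S$, let $\cD_x$ be the kernel of $\cD(S)\to\cD(S\smallsetminus x)$. In any presentation it is $\MF_0$ of the Taylor series of $f$ at $x$ \cite{Or,Pr}. In particular it does not change when the neighbourhood is refined, and it is diagonally generated.

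By Theorem~\ref{thm:main}(a) and (e), the following two objects depend only on $\cD_x$:
\begin{itemize}
\item a quotient ring $\widehat O_x$ of $H^{\rm ev}Z(\cD_x)$, namely the Jacobian ring of its potential $\Theta|_{\xi=0}$;
\item a presentation of $\widehat O_x$ as the Jacobian ring of a power series of order at least three, up to a change of coordinates that preserves the series and induces the identity on $\widehat O_x$.
\end{itemize}
In a presentation of $\cD$, the ring $H^{\rm ev}Z(\cD_x)$ is the even Koszul homology of the $\partial_if$, completed at $x$. The quotient map is the projection onto its part of degree zero. Thus $\widehat O_x$ is the completed local ring of $\Crit(f)$. The power series is what remains of $f$ after its quadratic part is split off.

\emph{The structure sheaf.} In a presentation, $HZ(\cD(S))$ is the Koszul homology of $df$ on $U$ \cite{LP,Pr}. The identification is given by the Hochschild--Kostant--Rosenberg map, as in Proposition~\ref{prop:MF}, and is compatible with completion. Hence the image of
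\[
H^{\rm ev}Z(\cD(S))\longrightarrow\prod_{x\in S}\widehat O_x
\]
is the coordinate ring of $\Crit(f)$.

This image is defined without reference to the presentation. So the coordinate rings attached to all presentations agree on overlaps, as subrings of $\prod_x\widehat O_x$. They glue to a sheaf of rings on $X$, which defines $\widetilde X$.

\emph{The section.} Two presentations $(U,f)$ and $(U',g)$ over the same $S$ give two sections of $\mathcal S_{\widetilde X}$. This sheaf embeds in the coherent sheaf $\mathcal O_U/I^2$. It is therefore enough to compare the two sections after completion at each closed point $x$.

Split off the quadratic parts, $f=f'+q$ and $g=g'+q'$. Since $\mathcal S_{\widetilde X}$ does not depend on the embedding, the completed sections are represented by $f'$ and $g'$. By the second item above, a change of coordinates inducing the identity on $\widehat O_x$ takes $f'$ to $g'$. So the two sections agree. They glue to the required d-critical structure $s$.
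\end{proof}

\begin{remark}
An orientation of $(\widetilde X,s)$ yields the perverse sheaf of \cite{BBDJS} and, when $X$ is a scheme, the motive of \cite{BJM}. By Theorem~\ref{thm:dcrit}, both depend only on the sheaf of categories $\cD$ and on that orientation.
\end{remark}

\end{document}
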